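\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[scale=0.8,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb E}\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbT}{\mathbb T}
\newcommand{\bE}{\mathbf E}\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\ind}{\mathbf 1}\newcommand{\dd}{\mathrm d}
\newcommand{\F}{\mathrm F}\newcommand{\sB}{\mathsf B}
\newcommand{\en}{\mathrm{end}}\newcommand{\gep}{\varepsilon}

\newtheorem{assump}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
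\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Non-directed polymers in random environments:\\
disorder is always relevant up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the \emph{non-directed polymer} on $\bbZ^d$: a simple random walk weighted by the exponential of the sum of $\beta\omega_x-h$ over its range, where $(\omega_x)$ is an i.i.d.\ field. When the annealed free energy is positive, the annealed model is a weakly self-avoiding walk. We prove that in dimensions $d=2,3,4$ the quenched free energy is then strictly smaller than the annealed one, however weak the disorder and however strong the self-repulsion. For this model, this confirms the prediction of Le Doussal and Machta in dimension three and decides the marginal dimension four. The proof does not require any knowledge of the critical exponents. It goes through a Harris criterion valid in every dimension $d\ge2$: disorder opens a free energy gap as soon as the bubble diagram of the annealed model diverges.
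\end{abstract}

\section{Introduction}

The non-directed polymer is a random walk which collects a random reward at each site of its range. It was introduced by Huang \cite{H19}. Berger, Huang, Torri and Wei \cite{BHTW} determined its phase diagram in dimension one, where the range is an interval; see \cite{Bou} for finer results. In higher dimension, the available results concern the intermediate disorder regime \cite{H19} or heavy-tailed environments \cite{BTW,TW}. This article addresses the first question that one asks about a disordered system: does a fixed, arbitrarily small amount of disorder separate the quenched model from the annealed one?

\subsection{The model}

Let $S$ be the simple random walk on $\bbZ^d$ started at $0$, with law $\bP$ and range $\cR_N=\{S_0,\dots,S_N\}$. Let $\omega=(\omega_x)_{x\in\bbZ^d}$ be i.i.d.\ with law $\bbP$. For $\beta>0$ and $h\in\mathbb R$, the polymer measure and the partition function are
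\[
\frac{\dd\bP^\omega_{N,\beta,h}}{\dd\bP}=\frac1{Z^\omega_{N,\beta,h}}\exp\Big(\sum_{x\in\cR_N}(\beta\omega_x-h)\Big),\qquad
Z^\omega_{N,\beta,h}=\bE\Big[\exp\Big(\sum_{x\in\cR_N}(\beta\omega_x-h)\Big)\Big].
\]

\subsection{Setting of the paper}

We take $d\ge2$, and $\beta,h$ do not depend on $N$.

\begin{assump}\label{ass}
The variable $\omega_0$ takes values in $[-\infty,\infty)$, is not a.s.\ constant, and satisfies $\lambda(\beta):=\log\bbE[e^{\beta\omega_0}]<\infty$.
\end{assump}

With $g:=\lambda(\beta)-h$, we have $\bbE Z^\omega_{N,\beta,h}=\bE[e^{g|\cR_N|}]$. The \emph{annealed free energy} is
\[
\F:=\lim_{N\to\infty}\frac1N\log\bE\big[e^{g|\cR_N|}\big].
\]
If $g\le0$ and $\omega_0$ is finite, the quenched and annealed free energies both vanish, as one sees by confining the walk to a large box. If $g>0$ then $\F\in(0,g]$, since a drift $\gep$ costs $O(\gep^2N)$ and produces a range of order at least $\gep N$. The annealed model then pays a factor $e^{-g}$ for each step onto a site already visited. It is a weakly self-avoiding walk, which becomes strictly self-avoiding as $g\to\infty$.

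\subsection{Presentation of the main result}

Up to dimension four, the two free energies differ as soon as the annealed one is positive.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3,4\}$, $\beta>0$ and $h<\lambda(\beta)$. Under Assumption~\ref{ass}, there is $c>0$ such that for all large $N$,
\begin{equation}\label{eq:main}
\bbE\Big[\big(Z^\omega_{N,\beta,h}/\bbE Z^\omega_{N,\beta,h}\big)^{1/2}\Big]\le e^{-cN}.
\end{equation}
In particular, by the Borel--Cantelli lemma,
\[
\limsup_{N\to\infty}\frac1N\log Z^\omega_{N,\beta,h}\le\F-2c\qquad\bbP\text{-a.s.}
\]
\end{theorem}

Two cases deserve mention.
\begin{itemize}
\item[(a)] If $\omega_0$ is centered and $h=0$, we get the polymer without external field of \cite{BHTW}. It has no high temperature phase in these dimensions.
\item[(b)] If $\omega_0=0$ with probability $p$ and $\omega_0=-\infty$ otherwise, we get a weakly self-avoiding walk on a site percolation cluster. The theorem applies to every $p\in(0,1)$ and every $g>0$.
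\end{itemize}

\section{Some heuristics: rare dense regions}

Nothing in this section is used in the proofs.

For polymers, the Harris criterion \cite{Har} predicts that weak disorder is relevant when two independent annealed trajectories meet infinitely often. For directed polymers, relevance is proved by a change of measure adapted to the \emph{typical} trajectories, which are diffusive \cite{Lac10}. Here the typical annealed trajectories are not understood: in dimension three, not even the existence of their size exponent is known.

We use \emph{atypical} pieces of trajectory instead. Fill a very large cube $\Lambda$ with independent long strands, at a small density $\theta$. Two quantities compete.
\begin{itemize}
\item[(i)] The \emph{cost} of this pattern comes from the intersections between strands. It is at most of order $g\theta^2|\Lambda|$, whatever the shape of the strands.
\item[(ii)] Its \emph{visibility} is the error exponent of a test that detects the size-biasing of the environment along the pattern. Let $V(x)$ be the frequency of pairs of sites of a strand at relative position $x$. A quadratic test gives a visibility of order $\beta^4\|V\|_2^2\,\theta^2|\Lambda|$.
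\end{itemize}
A pattern whose visibility is much larger than its cost occurs along annealed trajectories far more often than a typical environment can support. This produces a free energy gap. Both quantities are of order $\theta^2|\Lambda|$, so the absence of a gap forces $\|V\|_2<\infty$, however small $\beta$ is.

It remains to rule this out. If $V\in\ell^2$, long strands can be glued at a bounded cost. This yields mean-field bounds, and in the end a nearly diffusive behavior. But two diffusive trajectories meet infinitely often when $d\le4$.

\section{Main results}

\subsection{Statement of the results}

Fix $g>0$. For a finite nearest-neighbor path $\gamma$, let $|\gamma|$ be its length, $R(\gamma)$ its range and $\gamma_\en$ its last site. Paths start at $0$ unless their position is specified. The \emph{critical weight} of $\gamma$ is
\[
w(\gamma):=(2d)^{-|\gamma|}\exp\big(-\F|\gamma|+g(|R(\gamma)|-1)\big).
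\]

\begin{definition}
The two-point functions and the \emph{bubble diagram} of the annealed model are
\[
G_n(x):=\sum_{|\gamma|=n,\ \gamma_\en=x}w(\gamma),\qquad G:=\sum_{n\ge0}G_n,\qquad \sB:=\sum_{x\in\bbZ^d}G(x)^2 .
\]
\end{definition}

Theorem~\ref{thm:main} is the combination of the next two statements.

\begin{theorem}[Harris criterion]\label{thm:harris}
Let $d\ge2$, $\beta>0$ and $g=\lambda(\beta)-h>0$. Under Assumption~\ref{ass}, if $\sB=\infty$ then \eqref{eq:main} holds for some $c>0$ and all large $N$.
\end{theorem}

\begin{proposition}\label{prop:bubble}
If $d\in\{2,3,4\}$, then $\sB=\infty$ for every $g>0$.
\end{proposition}

The gap has a consequence for trajectories: on average over the temperature, two polymers in the same environment share a positive fraction of their sites.

\begin{corollary}
Let $d\in\{2,3,4\}$ and let $\omega_0$ be standard Gaussian. Fix $g>0$ and set $h(\beta)=\beta^2/2-g$. For every $\beta_0>0$,
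\[
\liminf_{N\to\infty}\frac1N\int_0^{\beta_0}\bbE\,\big(\bE^\omega_{N,\beta,h(\beta)}\big)^{\otimes2}\big[|\cR_N\cap\cR_N'|\big]\,\beta\,\dd\beta>0 .
\]
\end{corollary}

\begin{proof}
By Gaussian integration by parts, the integral equals $-\bbE\log(Z/\bbE Z)$ with $Z=Z^\omega_{N,\beta_0,h(\beta_0)}$. This is at least $2cN$ by \eqref{eq:main} and Jensen's inequality.
\end{proof}

\subsection{Some comments on the results}

{\bf Comment 1.} Le Doussal and Machta \cite{LDM} predicted that any amount of disorder is relevant for self-avoiding walks in dimensions two and three. Lacoin \cite{Lac14a} proved the free energy gap for the strictly self-avoiding walk in dimension two, and stated the three-dimensional case as a conjecture; see \cite{Lac14b} and also \cite{CS}. The discussion in \cite{Lac14b} places $d=4$ on the irrelevant side, whereas Theorem~\ref{thm:main} shows that it is relevant for the present model. Gaps at arbitrarily weak disorder are known for directed polymers in dimensions $1+1$ and $1+2$ \cite{CV,Lac10} and for semi-directed ones \cite{Zyg}. We know of no earlier such result for an isotropic self-repelling polymer in dimension three or four.

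\smallskip\noindent
{\bf Comment 2.} Several ideas come from elsewhere. Fractional moments with a quadratic change of measure go back to \cite{GLT,Lac10}. Berger and Peres \cite{BP} used rare dense pieces of trajectory to detect the trail of a random walk. The insertion of patterns follows Kesten \cite{Kes}. Lemma~\ref{lem:halasz} uses the method of Hal\'asz \cite{Hal}, and the loop removal in Section~\ref{sec:bubble} is that of \cite{BFF}. The exchange argument of that section is related to the coupling of Markering \cite{Mar}.

\smallskip\noindent
{\bf Comment 3.} The bubble diagram of the strictly self-avoiding walk is finite for $d\ge5$ \cite{HS}. It diverges for the continuous-time weakly self-avoiding walk at small coupling in $d=4$ \cite{BBS}, and for the Ising model in $d=3,4$ \cite{DP}. These results do not apply to our model, so we prove Proposition~\ref{prop:bubble} in full.

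\smallskip\noindent
{\bf Comment 4.} We do not treat the strictly self-avoiding walk ($g=\infty$), since we glue paths by paying for their intersections. Also, the argument is by contradiction and gives no estimate on the size of the gap.

\subsection{Organisation of the proof and useful notation}

Section~\ref{sec:harris} proves Theorem~\ref{thm:harris}. Section~\ref{sec:bubble}, which is independent of it, proves Proposition~\ref{prop:bubble}. Two technical estimates are postponed to Appendix~\ref{sec:app}. Constants $c,C$ may change from line to line and depend only on $d$, $g$ and the law of $\beta\omega_0$.

We write $w(\Omega)=\sum_{\gamma\in\Omega}w(\gamma)$ for a set of paths, $f(E)=\sum_{x\in E}f(x)$ for $E\subset\bbZ^d$, and $\gamma(W)$ for the set of sites visited at times in $W$. If $\gamma$ is the concatenation of $\gamma^1,\dots,\gamma^k$, then
\begin{equation}\label{eq:sub}
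w(\gamma)\le w(\gamma^1)\cdots w(\gamma^k).
\end{equation}
Hence $A_n:=\sum_{|\gamma|=n}w(\gamma)$ is submultiplicative, $A_n\ge1$ and $A_n=e^{o(n)}$. Let $P_n:=w/A_n$ be the annealed law of paths of length $n$, with expectation $E_n$. Set $\alpha:=\F/(2g)\le\frac12$ and call $\gamma$ \emph{poor} if $|R(\gamma)|\le\alpha|\gamma|$. Then
\begin{equation}\label{eq:poor}
w(\text{poor paths of length }n)\le e^{-\F n/2}.
\end{equation}

A \emph{multiplier} is an even measurable function $K:\bbT^d\to[0,1]$. The torus carries its Haar probability measure, and $\|K\|$ is the $L^2$ norm. For finitely supported real functions on $\bbZ^d$, put
\[
Q_K(f,f'):=\int_{\bbT^d}K\,\hat f\,\overline{\hat f'},\qquad Q_K(f):=Q_K(f,f)\le\|f\|_2^2 .
\]
We identify sets with their indicators, and write $Q_K(\gamma)$ for $Q_K(R(\gamma))$.

We will use two elementary facts. First, suppose that a path $\sigma$ consists of \emph{pieces} $\gamma^1,\dots,\gamma^k$ and of $\ell$ further steps. Let $R_a$ be the range of the $a$-th piece, in its actual position, and $I:=\sum_{a<b}|R_a\cap R_b|$. Then $|R(\sigma)|\ge\sum_a|R_a|-I$ and $\|\sum_a\ind_{R_a}-\ind_{R(\sigma)}\|_2^2\le2I+\ell$. Therefore
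\begin{equation}\label{eq:glue}
w(\sigma)\ge e^{-gI-C\ell}\prod_aw(\gamma^a),\qquad Q_K(\sigma)\ge\tfrac12Q_K\Big(\sum_a\ind_{R_a}\Big)-2I-\ell .
\end{equation}
Second, if $R,R'$ are random finite sets and $X$ is independent of them with law $\mu$, then
\begin{equation}\label{eq:shift}
\big|E\,Q_K(R,R'+X)\big|\le E\big[|R||R'|\big]\int_{\bbT^d}|\hat\mu| .
\end{equation}
For $K=1$, the left-hand side is $E|R\cap(R'+X)|$.

\section{The Harris criterion: proof of Theorem \ref{thm:harris}}\label{sec:harris}

Let $\xi_x:=e^{\beta\omega_x-\lambda(\beta)}$ and $\xi^R:=\prod_{x\in R}\xi_x$, and set
\[
W_N:=\sum_{|\gamma|=N}w(\gamma)\,\xi^{R(\gamma)}=A_N\,Z^\omega_{N,\beta,h}/\bbE Z^\omega_{N,\beta,h}.
\]
\emph{Throughout this section we assume that \eqref{eq:main} fails}, that is
\begin{equation}\label{eq:H}
\limsup_{N\to\infty}\frac1N\log\bbE\sqrt{W_N}=0 .
\end{equation}
Our goal is to show that $\sB<\infty$.

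\subsection{From the disordered model to the annealed one}

The environment enters only through the following estimate.

\begin{proposition}\label{prop:pressure}
There are $c_1,C_1>0$ such that for every multiplier $K$,
\[
\limsup_{n\to\infty}\frac1n\log\sum_{|\gamma|=n}w(\gamma)e^{c_1Q_K(\gamma)}\le C_1\|K\|.
\]
\end{proposition}

The proof has three steps: (1) visible patterns have a small weight; (2) this bounds an exponential moment for paths in a cube; (3) filling the cube with independent strands removes the confinement.

\paragraph*{Step 1.}
Let $\Lambda=\{0,\dots,L-1\}^d$, and let $\bbP_R$ be the product measure $\xi^R\,\dd\bbP$. A family $\cA$ of non-empty subsets of $\Lambda$ is \emph{$a$-visible} if there is an event $\cE$, depending on $(\xi_x)_{x\in\Lambda}$, such that
\[
\bbP(\cE)\le e^{-a}\qquad\text{and}\qquad\bbP_R(\cE^c)\le e^{-a}\quad\text{for all }R\in\cA .
\]

\begin{lemma}\label{lem:pattern}
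Let $L$ be large. Let $\Omega$ be a set of paths in $\Lambda$ with the same length, first site and last site. Suppose that the family
\[
\cA=\big\{R(\sigma)\cup E:\ \sigma\in\Omega,\ E\subset\Lambda,\ |E|\le2L^{d-1/4}\big\}
\]
is $a$-visible, with $a\ge L$. Then $w(\Omega)\le\exp(-\frac a{4d}+CL^{d-1/4})$.
\end{lemma}

\begin{proof}
Tile $\bbZ^d$ by translates of $\Lambda$, called cells. A cell is \emph{of type $\cA$} for $\gamma$ if the trace of $R(\gamma)$ on it belongs to the corresponding translate of $\cA$. Put $\phi=e^{-a/(4d)}$ and $m=\lceil\phi N\rceil$.

\smallskip\noindent{\it Paths with many such cells do not contribute.}
Classify the paths of length $N$ with at least $m$ cells of type $\cA$ according to the sites $x_1,\dots,x_m$ at which they enter the first $m$ of them. Since $\sum_i|x_i-x_{i-1}|_1\le N$ (with $x_0=0$), there are at most $2^{dm}\binom{N+dm}{dm}\le(C/\phi)^{dm}$ classes.

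Let $W$ be the contribution of one class to $W_N$. Let $\Psi$ be the product over its $m$ cells of the translates of $e^{a/2}\ind_\cE+e^{-a/2}\ind_{\cE^c}$. For $\gamma$ in the class, both $\bbE[\Psi]$ and $\bbE[\xi^{R(\gamma)}/\Psi]$ are at most $(2e^{-a/2})^m$. By Cauchy--Schwarz,
\[
\bbE\sqrt W\le\bbE[\Psi]^{1/2}\,\bbE[W/\Psi]^{1/2}\le\sqrt{A_N}\,(2e^{-a/2})^m .
\]
The sum over all classes is at most $\sqrt{A_N}(Ce^{-a/4})^m$, which is exponentially small in $N$.

This argument only used visibility. By Lemma~\ref{lem:test}(i) it also applies to \emph{crowded} cells, those containing more than $L^{d-1/4}$ visited sites. So we may also discard the paths with at least $\alpha N/(2L^d)$ crowded cells. A path that is not poor visits at least $\alpha N/L^d$ cells. Let $\cG_N$ be the set of paths of length $N$ that have fewer than $m$ cells of type $\cA$ and visit at least $\alpha N/(2L^d)$ uncrowded cells. With \eqref{eq:poor}, we have shown that $\bbE\sqrt{W_N}\le\sqrt{w(\cG_N)}+e^{-c'N}$ for large $N$, where $c'=c'(a,L)>0$. By \eqref{eq:H}, $w(\cG_N)\ge e^{-o(N)}$ along a subsequence.

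\smallskip\noindent{\it Insertion.}
Given $\gamma\in\cG_N$, choose $m$ of its visited uncrowded cells, and a path $\sigma\in\Omega$ for each of them. At the first visit to a chosen cell, insert a closed path made of a geodesic, the translate of $\sigma$ to that cell, and a geodesic back. Geodesics are chosen by a fixed rule. Each insertion stays in its cell and multiplies the weight by at least $w(\sigma)e^{-CL^{d-1/4}}$.

The new path has length $O(N)$. It has at most $2m$ cells of type $\cA$, among which are all the chosen ones. Once the chosen cells are known, the insertions can be undone. Each path is therefore obtained at most $4^m$ times, and
\[
w(\cG_N)\Big(\frac{\alpha N}{2L^dm}\Big)^m\Big(w(\Omega)e^{-CL^{d-1/4}}\Big)^m\le4^me^{o(N)} .
\]
Take $m$-th roots and let $N\to\infty$ along the subsequence.
\end{proof}

\paragraph*{Step 2.}
Fix a multiplier $K$. We may assume that $\theta:=\|K\|>0$. Let $y\ge20\theta^2L^d$, and consider the paths $\sigma$ in $\Lambda$ with given endpoints, a given length at most $\theta L^d$, and $Q_K(\sigma)\ge y$. For $L$ large, each set $R=R(\sigma)\cup E$ of Lemma~\ref{lem:pattern} satisfies $|R|\le2\theta L^d$ and
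\[
Q_K(R)\ge\tfrac12y-|E|\ge\tfrac14y\ge\theta^2L^d+2\theta|R| .
\]
By Lemma~\ref{lem:test}(ii) and Lemma~\ref{lem:pattern}, these paths have weight at most $\exp(-cy+CL^{d-1/4})$. Moreover $Q_K(\sigma)\le L^d$, and the paths in $\Lambda$ of length at most $L^d$ have total weight $e^{o(L^d)}$. Summing over integer values of $y$, we find $c_1>0$, independent of $K$, such that as $L\to\infty$
\begin{equation}\label{eq:cube}
\sum_{\sigma\text{ in }\Lambda,\ |\sigma|\le\theta L^d}w(\sigma)e^{2c_1Q_K(\sigma)}\le\exp\big(C\theta^2L^d+o(L^d)\big).
\end{equation}

\paragraph*{Step 3.}
Fix a large $n$ and a possible endpoint $z$. Let $\mathcal Z$ be the sum of $w(\gamma)e^{c_1Q_K(\gamma)}$ over the paths of length $n$ ending at $z$, and let $\pi$ be the corresponding probability measure. It is enough to prove that $\log\mathcal Z\le C\theta n+o(n)$, uniformly in $z$.

Let $L\to\infty$ and $k=\lfloor\theta L^d/(4n)\rfloor$. For $i\le k$, sample independently:
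\begin{itemize}
\item a point $x_i$, uniform in a central subcube of $\Lambda$ of side $\lfloor L/2\rfloor$;
\item two points $y_i,y_i'$, uniform in $\{1,\dots,\lceil n^{3/4}\rceil\}^d$;
\item two paths $\gamma_i,\gamma_i'$ with law $\pi$.
\end{itemize}
Follow $x_i+y_i+\gamma_i$, then a geodesic, then $x_i+y_i'+\gamma_i'$ backwards. Two more geodesics turn this into a closed path based at $x_i$. Any $k$ points of $\Lambda$ lie on a path of length at most $CLk^{1-1/d}$: visit successively the subcubes of side about $Lk^{-1/d}$. Attach the $k$ closed paths to such a path through the points $x_i$.

We obtain a path $\sigma$ in $\Lambda$ made of $2k$ pieces and of
\[
\ell\le Ck\big(n^{3/4}+(n/\theta)^{1/d}\big)=k\,o(n)
\]
further steps. In particular $|\sigma|\le\theta L^d$. For fixed points $x_i,y_i,y_i'$, the path $\sigma$ determines the pieces. By \eqref{eq:glue} and Jensen's inequality, the logarithm of the left-hand side of \eqref{eq:cube} is at least
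\[
2k\log\mathcal Z+E\Big[c_1\sum_{a\ne b}Q_K(R_a,R_b)-(g+4c_1)I\Big]-k\,o(n).
\]
If $\mu$ is the law of the difference of two independent uniform points in a cube of side $s$, then $\int|\hat\mu|=s^{-d}$. By \eqref{eq:shift}, the expectation above is thus at least
\[
-Cn^2\big(k^2L^{-d}+kn^{-3d/4}\big)\ge-k\big(C\theta n+o(n)\big).
\]
Compare with \eqref{eq:cube}, divide by $2k$ and let $L\to\infty$. This proves Proposition~\ref{prop:pressure}.\qed

\subsection{Gluing paths at a bounded cost}

We now remove the factor $e^{o(n)}$ implicit in Proposition~\ref{prop:pressure}, at the price of a penalty at the two ends of the path.

\begin{proposition}\label{prop:glue}
We have $d\ge3$. There are $c_2>0$ and an even function $V\ge0$ in $\ell^2(\bbZ^d)$, with $V(0)\ge1$, such that the weights
\[
\tilde w(\gamma):=w(\gamma)e^{-\cV(\gamma)},\qquad\cV(\gamma):=V(R(\gamma))+V(R(\gamma)-\gamma_\en)
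\]
have the following properties.
\begin{itemize}
\item[(i)] For every multiplier $K$ and every $n\ge0$, $\ \sum_{|\gamma|=n}\tilde w(\gamma)e^{c_2Q_K(\gamma)}\le Ce^{C\|K\|n}$.
\item[(ii)] Let $\tilde G(x)$ be the sum of $\tilde w(\gamma)$ over the paths that end at $x$ and visit $x$ only once. Then $\tilde G\in\ell^2(\bbZ^d)$.
\end{itemize}
\end{proposition}

\paragraph*{Step 1: the pair function.}
Along a subsequence, the limits
\[
V_0(x):=\lim_N\frac1NE_N\big|R(\gamma)\cap(R(\gamma)-x)\big|
\]
exist for all $x$. If $f\ge0$ is finitely supported and $R$ is finite, then
\begin{equation}\label{eq:pairs}
\sum_xf(x)\,|R\cap(R-x)|\le\int|\hat f|\,|\hat\ind_R|^2 .
\end{equation}
Apply Proposition~\ref{prop:pressure} to $K=|\hat f|/\|f\|_1$. Since $A_N\ge1$, Jensen's inequality gives $\sum_xf(x)V_0(x)\le C\|f\|_2$. Hence $V_0\in\ell^2$.

In a large connected set, each site has another site at $\ell^\infty$ distance exactly $k$. By \eqref{eq:poor}, it follows that $\sum_{|x|_\infty=k}V_0(x)\ge\alpha$ for all $k\ge1$. When $d=2$, this gives $\|V_0\|_2^2\ge\sum_k\alpha^2/(8k)=\infty$. So $d\ge3$.

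\paragraph*{Step 2: connectors.}
We cut a long annealed trajectory into pieces that will serve as glue.

\begin{lemma}\label{lem:connector}
There is $C_0$ such that the following holds for each $n\ge1$. There is a finitely supported law $\nu$ on paths $\eta$ of positive length that visit their last site only once. It is invariant under signed permutations of the coordinates, and
\begin{equation}\label{eq:nu}
E_\nu\log\frac{w(\eta)}{n\,\nu(\eta)}\ge-1,\qquad E_\nu|\eta|\le C_0n .
\end{equation}
Moreover, the functions
\[
v(x)=\nu(x\in R(\eta)),\qquad v'(x)=\nu(x\in R(\eta)-\eta_\en),\qquad p(x)=\nu(\eta_\en=x)
\]
satisfy $\max(v,v',np)\le C_0V_0+e_n$, for some function $e_n\ge0$ with $\|e_n\|_2\le1/n$.
\end{lemma}

\begin{proof}
Take $\gamma$ with law $P_N$, where $N\to\infty$ along the subsequence of Step 1. Rank its sites $0,1,2,\dots$ in the order of first visit. Take an independent renewal process started at $0$, with gaps uniform in $\{n+1,\dots,2n\}$. Cut $\gamma$ at the first visit of each site whose rank is a renewal point. This gives $M$ complete pieces $\eta_1,\dots,\eta_M$ and a remainder $\eta_*$, all translated to the origin. By \eqref{eq:poor}, $EM\ge\alpha N/(3n)$ for large $N$. Set
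\[
\nu(\eta):=E\big[\#\{i\le M:\eta_i=\eta\}\big]/EM .
\]
Then $E_\nu|\eta|\le N/EM\le3n/\alpha$.

By \eqref{eq:sub} and $A_N\ge1$, an outcome $(\eta_1,\dots,\eta_M,\eta_*)$ has probability at most $n^{-M}w(\eta_*)\prod_iw(\eta_i)$. The numbers $w(\eta_*)\prod_i\nu(\eta_i)$ have total mass at most $e^{o(N)}$. Jensen's inequality therefore gives
\[
EM\cdot E_\nu\log\frac{n\,\nu(\eta)}{w(\eta)}\le o(N).
\]
This proves \eqref{eq:nu} for large $N$.

A given positive rank is a renewal point with probability at most $1/n$. Two given positive ranks are consecutive renewal points with probability at most $1/n^2$. Hence
\[
\limsup_N\max(v,v',np)(x)\le C_0V_0(x)\quad\text{for each }x,\qquad C_0:=3/\alpha .
\]
Uniformly in $N$, the three functions have $\ell^1$ norm at most $Cn$, and they are at most $Cn^2/|x|$ by Markov's inequality. Their excess over $C_0V_0$ thus tends to $0$ uniformly, and then in $\ell^2$.
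\end{proof}

In particular $\|v\|_2$, $\|v'\|_2$ and $n\|p\|_2$ are bounded uniformly in $n$. Since $d\ge3$, Lemma~\ref{lem:halasz} gives
\begin{equation}\label{eq:transient}
\|p\|_\infty\le\frac Cn,\qquad\sum_{k\ge2}\int|\hat p|^k\le\frac C{n^2}.
\end{equation}

\paragraph*{Step 3: chains.}
A \emph{chain} $\sigma$ is a concatenation of independent pieces: $M$ \emph{connectors} with law $\nu$, and some \emph{inserts} $\zeta$ with a law $\pi$ to be chosen. We use two kinds of chains:
\begin{itemize}
\item[(I)] every second connector is followed by an insert of length $n$;
\item[(II)] every connector is followed by an insert of length at most $\sqrt n$.
\end{itemize}
We bound the expected intersection of two pieces as follows.
\begin{itemize}
\item Pairs separated by at least two connectors contribute at most $CM$ in total, by \eqref{eq:shift} and \eqref{eq:transient}. There remain $O(M)$ pairs.
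\item Two connectors contribute at most $\|v\|_2\|v'\|_2\le C$.
\item A connector and an insert separated by one connector contribute at most $(n+1)\|p\|_2\max(\|v\|_2,\|v'\|_2)\le C$.
\item Two inserts separated by one connector occur only in case (II). They contribute at most $Cn\|p\|_\infty\le C$.
\item An insert and its two neighbors contribute at most $E[v'(R(\zeta))+v(R(\zeta)-\zeta_\en)]$.
\end{itemize}
Define $V:=(g+2c_1)C_0V_0+\ind_{\{0\}}$. Since $e_n(E)\le2$ when $|E|\le n+1$, we get
\begin{equation}\label{eq:chainI}
(g+2c_1)\,EI\le CM+\sum_{\text{inserts}}E\,\cV(\zeta).
\end{equation}
We will compare chains with the series
\begin{equation}\label{eq:S}
\cS:=\sum_\sigma w(\sigma)\exp\Big(c_1Q_K(\sigma)-\big(C_1\|K\|+\tfrac1n\big)|\sigma|\Big),
\end{equation}
which is finite by Proposition~\ref{prop:pressure} and does not depend on $M$.

\paragraph*{Step 4: proof of (i).}
The case $n=0$ is trivial. Let $c_2=c_1/4$, let $\mathcal Z$ be the sum in (i), and let $\pi=\tilde we^{c_2Q_K}/\mathcal Z$ on paths of length $n$. Consider a chain of kind (I), with $M$ even.

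Let $\Sigma$ and $\Sigma'$ be the sums of the indicators of the ranges of the inserts and of the connectors, respectively. Then $Q_K(\Sigma+\Sigma')\ge Q_K(\Sigma)+2Q_K(\Sigma,\Sigma')$. Expand the right-hand side over pairs of pieces. By \eqref{eq:shift} and \eqref{eq:transient}, the pairs separated by at least two connectors contribute at least $-CM$ in expectation. Each insert $\zeta$ has at most four nearer connectors. Averaging over such a connector and using Cauchy--Schwarz, we bound the corresponding term by $CQ_K(\zeta)^{1/2}$ in absolute value. With \eqref{eq:glue}, we obtain
\begin{equation}\label{eq:chainQ}
E\,Q_K(\sigma)\ge\tfrac14\sum_{\text{inserts}}E\,Q_K(\zeta)-2EI-CM .
\end{equation}

The pieces are determined by $\sigma$ and the lengths of the connectors. Since $\sum_{\ell\ge1}\frac1ne^{-\ell/n}\le1$, we have
\[
\cS\ge\sum_{\text{pieces}}n^{-M}w(\sigma)\exp\Big(c_1Q_K(\sigma)-\big(C_1\|K\|+\tfrac2n\big)|\sigma|\Big).
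\]
Apply Jensen's inequality under the law of the chain. By \eqref{eq:glue} and \eqref{eq:nu},
\[
\log\cS\ge\sum_{\text{inserts}}E\big[\log\mathcal Z+\cV(\zeta)-c_2Q_K(\zeta)\big]-gEI+c_1E\,Q_K(\sigma)-CM(1+\|K\|n).
\]
By \eqref{eq:chainI} and \eqref{eq:chainQ}, this is at least $\frac M2\log\mathcal Z-CM(1+\|K\|n)$. Letting $M\to\infty$ proves (i).

\paragraph*{Step 5: proof of (ii).}
Let $f\ge0$ be finitely supported with $\|f\|_2=1$. Let $\Omega$ be a finite set of paths of positive length that visit their last site only once. It suffices to bound $\mathcal Z:=\sum_{\zeta\in\Omega}\tilde w(\zeta)f(\zeta_\en)$ by a constant. Assume $\mathcal Z>0$. Take $n$ so large that $K:=|\hat f|/(c_1n)$ is a multiplier and that all lengths in $\Omega$ are at most $\sqrt n$. Consider a chain of kind (II) with $\pi(\zeta)=\tilde w(\zeta)f(\zeta_\en)/\mathcal Z$.

Attach a triple $(y,x,k)$ to each insert: it starts at the $k$-th visit of $\sigma$ to the site $y$, and has displacement $x$. It then ends at the next visit to $y+x$. So $\sigma$ and the set of triples determine all the pieces. The preceding connector visits $y$ only once. An earlier piece, followed by $j\ge1$ connectors before the insert, visits $y$ at most $Cn\|p^{*j}\|_\infty$ times on average. Hence $Ek\le C$ by \eqref{eq:transient}.

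Give the weight $2^{-k}f(x)/n$ to a triple. For fixed $\sigma$, the total weight of all finite sets of triples with $y,y+x\in R(\sigma)$ is at most
\[
\exp\Big(\frac1n\sum_xf(x)\,|R(\sigma)\cap(R(\sigma)-x)|\Big)\le e^{c_1Q_K(\sigma)},
\]
by \eqref{eq:pairs}. Since $\|K\|=1/(c_1n)$, we get
\[
\cS\ge\sum_{\text{pieces}}w(\sigma)\,e^{-C|\sigma|/n}\prod_{\text{inserts}}\frac{2^{-k}f(\zeta_\en)}n .
\]
Jensen's inequality with \eqref{eq:glue}, \eqref{eq:nu} and \eqref{eq:chainI} gives $\log\cS\ge M(\log\mathcal Z-C)$. Letting $M\to\infty$ proves (ii), and Proposition~\ref{prop:glue}.\qed

\subsection{Removing the end penalties}

We first show that, at suitable scales, almost all paths contain many points where the penalty is bounded. We then cut paths at such points. For finite sets, write
\[
\langle R,R'\rangle:=\sum_{x\in R,\ y\in R'}V(x-y).
\]

\begin{lemma}\label{lem:regular}
We have $A_n\le(n+1)^C$ for all $n$. There is $\kappa$ such that for every $q\ge1$ there are infinitely many integers $r$ with
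\[
w\big(|\gamma|\le20r,\ \langle R(\gamma),R(\gamma)\rangle>\kappa r\big)\le r^{-q}.
\]
\end{lemma}

\begin{proof}
For real $m>0$, let $\tau_m=\inf\{\tau\ge0:\|(V-\tau)_+\|_1\le m\}$ and $V_m=(V-\tau_m)_+$. Then $\tau_m$ is non-increasing, $\|V_m\|_1\le m$, and
\begin{equation}\label{eq:tau}
\int_0^\infty\tau_m\,\dd m=\int_0^\infty\|(V-\tau)_+\|_1\,\dd\tau=\tfrac12\|V\|_2^2 .
\end{equation}
In particular $m\tau_m\le C$. Let $Q_m$ be the form associated with the multiplier $|\hat V_m|/m$. Since $V\le V_m+\tau_m$,
\begin{equation}\label{eq:split}
\langle R,R'\rangle\le m\sqrt{Q_m(R)Q_m(R')}+\tau_m|R||R'| .
\end{equation}
By Proposition~\ref{prop:glue}(i),
\begin{equation}\label{eq:Qm}
\sum_{|\gamma|=n}\tilde w(\gamma)e^{c_2Q_m(\gamma)}\le Ce^{Cn/m}.
\end{equation}

\smallskip\noindent{\it Cutting a path.}
Let $n\ge2$. Partition $\{0,\dots,n\}$ into consecutive intervals $W_1,\dots,W_k$ of sizes $s_1,\dots,s_k$. Take the sizes $1,2,4,\dots$ from both ends, with one more interval in the middle, so that neighboring sizes differ by a factor at most $8$. Then $k\le C\log n$. For $\gamma$ of length $n$ and $t\in W_i$, put
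\[
y_i(t)=V\big(\gamma(W_{i-1}\cup W_i\cup W_{i+1})-\gamma_t\big),
\]
where indices out of range are ignored. If $|\gamma(W_i)|>\alpha s_i/4$, call $t\in W_i$ \emph{admissible} when $y_i(t)$ is at most twice its average over the sites of $\gamma(W_i)$. Otherwise, all of $W_i$ is admissible. In both cases there are at least $\alpha s_i/8$ admissible times.

Choose admissible times $t_i\in W_i$ and let $\eta_a=\gamma[t_a,t_{a+1}]$. Then $\sum_a\cV(\eta_a)\le2\sum_iy_i(t_i)$. Let $\chi_i(\eta)$ indicate that $\eta$ contains a poor subpath of length at least $s_i/4$. We claim that for a small enough constant $\gep>0$,
\begin{equation}\label{eq:yi}
2y_i(t_i)\le C+\sum_{a=i-2}^{i+1}\Big(\frac{c_2}9Q_{\gep s_i}(\eta_a)+C\sqrt{s_i}\,\chi_i(\eta_a)\Big).
\end{equation}
Indeed, these four pieces cover $W_{i-1}\cup W_i\cup W_{i+1}$. If $|\gamma(W_i)|>\alpha s_i/4$, then \eqref{eq:split} with $m=\gep s_i$ gives $y_i(t_i)\le C\gep\sum_aQ_{\gep s_i}(\eta_a)+C/\gep$. Otherwise $\chi_i(\eta_{i-1})+\chi_i(\eta_i)\ge1$, and $y_i(t_i)\le C\sqrt{s_i}$ by Cauchy--Schwarz.

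By \eqref{eq:sub} and \eqref{eq:yi}, $w(\gamma)$ is at most $C^k\prod_a\tilde w(\eta_a)e^{\Phi_a(\eta_a)}$, where $\Phi_a$ is a sum of at most eight terms from \eqref{eq:yi}. We may allow a ninth term, and use $e^{x_1+\dots+x_9}\le\sum_le^{9x_l}$. For each length $\ell\le Cs_i$, the sum of $\tilde we^{c_2Q_{\gep s_i}}$ over paths of length $\ell$ is bounded by \eqref{eq:Qm}. So is the sum of $\tilde we^{C\sqrt{s_i}\chi_i}$, because the paths with $\chi_i=1$ have weight at most $e^{o(s_i)-\F s_i/8}$.

Now average over the admissible choices of $(t_i)$, which form a proportion at least $(\alpha/8)^k$ of all choices. We get $A_n\le C^k$, which is the first statement. With the ninth term $\frac{c_2}9Q_m(\eta_b)$ attached to one piece, the same computation gives the bound
\begin{equation}\label{eq:extra}
C^ke^{Cs_b/m}.
\end{equation}

\smallskip\noindent{\it Choice of the scale.}
Let $n\le20r$, $\rho=r/(q\log r)$ and $m_a=\rho\sqrt{s_a/r}\le5\rho$. By \eqref{eq:extra} and Markov's inequality, there is $C_2$, independent of $q$, with the following property for large $r$. Outside a set of weight $r^{-q-2}$, every path of length $n$ has an admissible choice for which
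\[
Q_{m_a}(\eta_b)\le C_2\big(s_b/m_a+q\log r\big)\qquad\text{for all }a,b .
\]
For this choice, $m_aQ_{m_a}(\eta_a)\le C\sqrt{s_ar}$ and $m_aQ_{m_a}(\eta_b)\le Cr$. Apply \eqref{eq:split} with $m=m_a$ to each pair of pieces with $s_a\le s_b$. This gives
\[
\langle R(\gamma),R(\gamma)\rangle\le C\sum_{s_a\le s_b}\Big(r(s_a/r)^{1/4}+\tau_{m_a}s_as_b\Big)\le Cr+C\frac{r^2}{\rho^2}\sum_am_a^2\tau_{m_a}.
\]
Set $u(s)=\frac1s\int_0^sm\tau_m\,\dd m$. Since the $m_a$ grow geometrically and $\tau$ is monotone, the right-hand side is at most $Cr\,(1+q\,u(5\rho)\log r)$. By \eqref{eq:tau}, $\int_0^\infty u(s)\,\dd s/s<\infty$, so $\liminf_{s\to\infty}u(s)\log s=0$. Also $u(s')\le2u(s)$ for $s'\in[s/2,s]$. Hence $q\,u(5\rho)\log r\le1$ for infinitely many integers $r$.
\end{proof}

\subsubsection*{Conclusion of the proof of Theorem \ref{thm:harris}}

Let $r$ be large and as in Lemma~\ref{lem:regular}. The constants below depend neither on $q$ nor on $r$. Call a time $t$ of $\gamma$ \emph{good} if
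\[
\gamma_t\notin\gamma([t-8r,t-1])\qquad\text{and}\qquad V\big(\gamma([t-8r,t+8r])-\gamma_t\big)\le2\kappa/\alpha ,
\]
with time intervals truncated to $[0,|\gamma|]$. A good time remains good in any subpath that contains it. By Proposition~\ref{prop:glue}(i),
\begin{equation}\label{eq:short}
w(\text{paths of length at most $2r$ with both ends good})\le Cr .
\end{equation}

A \emph{window} is a time interval $(s,s+r]\subset[0,|\gamma|]$. It is \emph{defective} if it has fewer than $\alpha r/2$ good times. Let $\cX$ be the set of paths of length at most $20r$ that have a defective window. Then
\begin{equation}\label{eq:X}
w(\cX)\le2r^{-q}.
\end{equation}
Indeed, as in \eqref{eq:poor}, the paths of length at most $20r$ having a window with fewer than $\alpha r$ first visits weigh at most $r^Ce^{-\F r/2}$. And if $\langle R(\gamma),R(\gamma)\rangle\le\kappa r$, all but at most $\alpha r/2$ first visits are good. Note also that in a longer path, a defective window together with $8r$ steps on each side forms an element of $\cX$.

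For $z\in[0,1)$, let $G^z(x)$ be the sum of $z^{|\gamma|}w(\gamma)$ over the paths ending at $x$. Let $H^z$ be its restriction to paths with both ends good, and $H^z_>$ its further restriction to lengths at least $r$. The norms
\[
X(z)=\|H^z\|_2,\qquad Y(z)=\|G^z\|_2
\]
are finite and continuous in $z$, with $X(0)\le1\le Y(z)$.

Consider a path of length at least $2r$. Either it begins or ends with an element of $\cX$, or it can be cut at a good time in its first window and in its last one. Hence $Y\le r^C(1+X)+4r^{-q}Y$. Similarly, we can average over the good times of the first window. This gives
\begin{equation}\label{eq:YX}
Y\le r^C(1+X),\qquad\|H^z_>\|_\infty\le CX^2/r+2r^{-q}Y .
\end{equation}

For a path of length $n$ with good ends, set
\[
T_1=V\big(\gamma((8r,n])\big),\qquad T_2=V\big(\gamma([0,n-8r))-\gamma_n\big).
\]
If $T_1+T_2<1$, then $w(\gamma)\le C\tilde w(\gamma)$, and the last site is visited only once because $V(0)\ge1$. Therefore
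\begin{equation}\label{eq:duhamel}
H^z(x)\le C\tilde G(x)+\sum_{\text{good ends},\ \gamma_\en=x}z^{|\gamma|}w(\gamma)\,(T_1+T_2).
\end{equation}
We bound the $\ell^2$ norm of the term with $T_1$. The term with $T_2$ is its mirror image. Let
\[
\gep_r:=\frac1r\sup_{|E|\le2r+1}\Big(\sum_yV(E+y)^2\Big)^{1/2}.
\]
Splitting $V$ into a finitely supported part and a part with small $\ell^2$ norm shows that $\gep_r\to0$.

Expand $T_1$ as a sum over sites. For each site let $s$ be its first visit after time $8r$. There are three cases.
\begin{itemize}
\item[(a)] One of $(s-r,s]$ and $(s,s+r]$ is a defective window. Then the site lies on a subpath that belongs to $\cX$. Cutting at the ends of this subpath, we bound the contribution by $(20r+1)\,w(\cX)\,\|V\|_2\,Y^2$.
\item[(b)] Both are windows and neither is defective. Cut at a good time in each of them, and average over the choices. With $\eta$ running over the paths of \eqref{eq:short}, the contribution at $x$ is at most
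\[
\frac C{r^2}\sum_\eta w(\eta)\sum_yH^z(y)\,V(R(\eta)+y)\,H^z(x-y-\eta_\en).
\]
Its $\ell^2$ norm is at most $C\gep_rX^2$.
\item[(c)] The first window is not defective, and $s+r>n$. Cut in the first window only. The contribution at $x$ is at most
\[
\frac Cr\sum_\eta w(\eta)\,H^z_>(x-\eta_\en)\,V(R(\eta)+x-\eta_\en).
\]
Its $\ell^2$ norm is at most $Cr\gep_r\|H_>^z\|_\infty$.
\end{itemize}
Combining this with \eqref{eq:X}--\eqref{eq:duhamel} and Proposition~\ref{prop:glue}(ii), we find $C_3\ge1$ such that
\[
X(z)\le C_3+C_3\big(\gep_r+r^{C_3-q}\big)(1+X(z))^2\qquad\text{for all }z\in[0,1).
\]
Take $q=C_3+1$, and then $r$ so large that $C_3(\gep_r+r^{-1})(2+C_3)^2<1$. The continuous function $X$ starts below $C_3+1$ and can never take this value. So $X$ is bounded on $[0,1)$, and so is $Y$ by \eqref{eq:YX}. Letting $z\uparrow1$ gives $\sB<\infty$.\qed

\section{The bubble diagram: proof of Proposition \ref{prop:bubble}}\label{sec:bubble}

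Assume that $\sB<\infty$. We derive mean-field bounds, deduce that the annealed walk is almost diffusive, and reach a contradiction when $d\le4$.

\subsection{Mean-field bounds}

\begin{lemma}\label{lem:meanfield}
We have $A_n\le A:=e^{g\sB}$ for all $n$. The numbers
\[
u_j:=4^j\sup\big\{\|G_\ell\|_\infty:\ \ell\ge\lfloor2^{j-4}\rfloor\big\},\qquad j\ge0,
\]
are summable.
\end{lemma}

\begin{proof}
If $A_n=\max_{t\le n}A_t$, then $P_n(x\in R(\gamma))\le G(x)$ by \eqref{eq:sub}. By \eqref{eq:glue} and Jensen's inequality, $A_{2n}\ge A_n^2e^{-g\sB}$ for such $n$. So $a_n:=\log\max_{t\le n}A_t-g\sB$ satisfies $a_{2n}\ge2a_n$ for all $n$. As $a_n=o(n)$, we get $a_n\le0$.

Next, concatenate two paths of the same length $t$. Stop the first one when it first hits the range of the second one. Continue with the second one from its last visit to that site. These two parts share only one site, so the weight of the resulting path is the product of their weights. The two discarded parts have opposite displacements, and together with the resulting path they determine the original pair. Hence $\sum_tG_t*G_t\le\sB\,G$. Since $\hat G_t$ is real,
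\[
\sum_{t,t'}\int\hat G_t^2\hat G_{t'}^2=\Big\|\sum_tG_t*G_t\Big\|_2^2\le\sB^3 .
\]
If $\ell\ge2t+2t'$, then $\|G_\ell\|_\infty\le A\int\hat G_t^2\hat G_{t'}^2$ by \eqref{eq:sub}. Average over $t,t'\in(2^{j-7},2^{j-6}]$ and sum over $j\ge7$.
\end{proof}

We will use the following \emph{decoupling}. If a path with law $P_n$ is cut into $k$ pieces at deterministic times, the joint law of the pieces is at most $A^k$ times a product of laws $P_\ell$. Also, $P_n(x\in R(\gamma))\le AG(x)$.

\subsection{Almost diffusive behavior}

Let $\sigma_n^2=E_n|\gamma_n|^2$ and $D_J=\max_{1\le n\le2^J}\sigma_n^2/n\ge1$.

\begin{lemma}\label{lem:diffusive}
For $J\ge2$, we have $D_J\le\exp(C\sqrt{\log J})$.
\end{lemma}

This lemma concludes the proof of Proposition~\ref{prop:bubble}. Indeed, by Chebyshev's inequality, $\|G_{2^J}\|_\infty\ge c(2^JD_J)^{-d/2}$. For $d\le4$ we get
\[
u_J\ge cD_J^{-2}\ge c\exp(-C\sqrt{\log J}),
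\]
which is not summable.

\begin{proof}[Proof of Lemma \ref{lem:diffusive}]
Let $J$ be large, $2^{J-1}<N\le2^J$ and $D=D_{J-1}$. Write $N=a+b$ with $|a-b|\le1$. We compare $\sigma_N^2$ with $\sigma_a^2+\sigma_b^2$.

\smallskip\noindent{\bf Step 1: a telescoping sum.}
Let $(\gamma,\gamma')$ have law $P_N\otimes P_a$, and set $Y=\gamma_N-\gamma_a$. For $t\le a$ let
\[
\Theta(t)=|\gamma_t|^2-|\gamma_t'|^2+(\gamma_t-\gamma_t')\cdot Y .
\]
Then $E\Theta(a)=E_N|\gamma_a|^2-\sigma_a^2+E_N[\gamma_a\cdot Y]$. Adding the same quantity with $a$ and $b$ exchanged gives $\sigma_N^2-\sigma_a^2-\sigma_b^2$, by time reversal. So it suffices to bound $E\Theta(a)$.

Put $t_i=(a-2^i)_+$, $i_0=\lceil J/2\rceil$ and $\Delta_i=\Theta(t_i)-\Theta(t_{i+1})$. By decoupling and Cauchy--Schwarz, $E|\Theta(a)-\Theta(t_{i_0})|\le CD2^{3J/4}$. It remains to bound $E\Delta_i$ for $i\ge i_0$ with $2^i<a$.

The variable $\Delta_i$ is a sum of products of two displacements. One is over $[t_{i+1},t_i]$, and the other is over $[0,t_i]$, $[0,t_{i+1}]$ or $[a,N]$. Hence
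\begin{equation}\label{eq:Xi}
|\Delta_i|\le CD2^{(i+J)/2}\,\Xi,\qquad\Xi:=\sum_{\mathsf s}\frac{|\mathsf s|^2}{D\,n_{\mathsf s}} .
\end{equation}
Here $\mathsf s$ runs over these displacements of $\gamma$ and $\gamma'$, with $n_{\mathsf s}=2^i$ for the first kind and $n_{\mathsf s}=2^J$ for the second. We consider the measure $\bar P(\cdot):=E[\Xi;\,\cdot\,]$, whose total mass is at most $C$.

\smallskip\noindent{\bf Step 2: exchanging the pasts.}
For $u\in U:=\{t_i+1,\dots,a\}$, let $T_u$ be the involution that exchanges the first $u$ increments of $\gamma$ and $\gamma'$. Then $\Delta_i\circ T_u=-\Delta_i$.

In each of the two paths of $T_u(\gamma,\gamma')$, count the sites visited both at a time $\le u$ and at a time $\ge u$. Let $I_u$ be the sum of the two counts, and set
\[
\Pi_u=e^{-gI_u},\qquad\cN=\sum_{u\in U}\Pi_u .
\]
The product $w(\gamma)w(\gamma')\Pi_u$ contains the interaction of each of the two pasts with each of the two futures. It is therefore invariant under $T_u$. Consequently
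\[
E\Delta_i=\sum_{u\in U}E\Big[\Delta_i\frac{\Pi_u}\cN\Big]=\frac12\sum_{u\in U}E\Big[\Delta_i\Pi_u\Big(\frac1\cN-\frac1{\cN\circ T_u}\Big)\Big].
\]
By the same invariance, $|E\Delta_i|\le\sum_uE[\,|\Delta_i|\,\Pi_u\,(1/\cN-1/\cN\circ T_u)_+]$. The positive part is at most $1/\cN$, and at most $|\cN\circ T_u-\cN|/\cN^2$. So for any $c_3>0$, \eqref{eq:Xi} gives
\begin{equation}\label{eq:ward}
\frac{|E\Delta_i|}{CD2^{(i+J)/2}}\le\bar P\big(\cN<c_32^i\big)+\frac1{c_3^24^i}\sum_{u,v\in U}\bar P\big(\Pi_v\circ T_u\ne\Pi_v\big).
\end{equation}

\smallskip\noindent{\bf Step 3: long loops.}
Let $\zeta$ be one of the paths of $T_v(\gamma,\gamma')$ or of $T_vT_u(\gamma,\gamma')$. A \emph{loop} of $\zeta$ is a time interval $[s,t]$ with $s<t$ and $\zeta_s=\zeta_t$. We claim that
\[
\bar P(\zeta_s=\zeta_t)\le C4^{-j}u_j\qquad\text{if }2^j\le t-s<2^{j+1}.
\]
This is trivial for $j<4$. Otherwise, consider one term $|\mathsf s|^2$ of $\Xi$. Decouple at $s,t,u,v$ and at the ends of the interval defining $\mathsf s$. This splits $[s,t]$ into at most five parts. Decouple also at the middle of the longest part, which gives two pieces of $\zeta$ of length at least $2^{j-4}$. Bound $|\mathsf s|^2$ by $C$ times the sum of the squared displacements of the pieces that compose it. In each resulting term, one of the two long pieces carries no such factor. Integrating over it first proves the claim.

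There are at most $C4^j$ such intervals $[s,t]$ around a given time. Hence, for every time $t_*$,
\begin{equation}\label{eq:loop}
\bar P\big(\zeta\text{ has a loop of length}\ge\ell\text{ containing }t_*\big)\le C\sum_{j\le J:\ 2^{j+1}>\ell}u_j .
\end{equation}

Let $u\ne v$, and cut the paths at $u$ and $v$. The pairs of segments that meet at time $v$ are the same in $T_v(\gamma,\gamma')$ and in $T_vT_u(\gamma,\gamma')$. So $\Pi_v\circ T_u=\Pi_v$, unless one of these four paths has a loop containing both $u$ and $v$. By \eqref{eq:loop},
\begin{equation}\label{eq:second}
4^{-i}\sum_{u,v\in U}\bar P\big(\Pi_v\circ T_u\ne\Pi_v\big)\le C2^{-i}+C\sum_{j\le J}u_j\min(1,2^{j-i}).
\end{equation}

\smallskip\noindent{\bf Step 4: a lower bound on $\cN$.}
Let $m$ be a power of two in $[2\log J,4\log J]$. Divide $[t_i,a]$ into $m$ blocks of length $2^i/m$. Define $I_u^\circ$ in the same way as $I_u$, but using only the increments in the block of $u$.

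Decouple both paths at the ends of all the blocks, at a cost $A^{2m+C}$. Under the product law, the blocks are independent of each other and of $\Xi$, and $EI_u^\circ\le C\sB$. Call a block \emph{bad} if the average of $I_u^\circ$ over it exceeds $C_4$. For $C_4$ large enough, Markov's inequality gives
\[
\bar P(\text{at least $m/2$ blocks are bad})\le CA^{2m}2^m(C/C_4)^{m/2}\le Ce^{-m}\le CJ^{-2}.
\]
Outside this event, at least $2^i/4$ times $u$ satisfy $I_u^\circ\le2C_4$.

If $I_u\ne I_u^\circ$, one of the paths of $T_u(\gamma,\gamma')$ has a loop that contains $u$ and leaves its block. By \eqref{eq:loop} and Markov's inequality, the $\bar P$-measure of the event that this happens for at least $2^i/8$ times $u$ is at most $C\sum_{j\le J}u_j\min(1,m2^{j-i})$. With $c_3=\frac18e^{-2gC_4}$, we obtain
\begin{equation}\label{eq:first}
\bar P\big(\cN<c_32^i\big)\le CJ^{-2}+C\sum_{j\le J}u_j\min(1,m2^{j-i}).
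\end{equation}

\smallskip\noindent{\it Conclusion.}
Insert \eqref{eq:second} and \eqref{eq:first} in \eqref{eq:ward} and sum over $i$. Since $\sum_i2^{i/2}\min(1,m2^{j-i})\le C\sqrt m\,2^{j/2}$, we get
\[
\sigma_N^2\le\sigma_a^2+\sigma_b^2+CDN\delta_J\le DN(1+C\delta_J),\qquad\delta_J:=J^{-2}+\sqrt{\log J}\sum_{j\le J}2^{(j-J)/2}u_j .
\]
Thus $D_J\le D_{J-1}(1+C\delta_J)$ for large $J$. By Lemma~\ref{lem:meanfield}, $\sum_{2\le J'\le J}\delta_{J'}\le C\sqrt{\log J}$, and the lemma follows.
\end{proof}

\appendix
\section{Technical estimates}\label{sec:app}

\subsection{A linear test and a quadratic test}

We use the Hanson--Wright inequality \cite[Thm.~1.1]{RV} in the following form. If $(\psi_x)$ are independent, centered and bounded by $1$, and $M$ is a real matrix with zero diagonal, then
\[
P\Big(\Big|\sum_{x,y}M_{xy}\psi_x\psi_y\Big|\ge t\Big)\le2\exp\Big(-c\min\Big(\frac{t^2}{\|M\|_{\mathrm{HS}}^2},\frac t{\|M\|_{\mathrm{op}}}\Big)\Big).
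\]

\begin{lemma}\label{lem:test}
There is $c>0$ such that the following holds in $\Lambda=\{0,\dots,L-1\}^d$.
\begin{itemize}
\item[(i)] The family of sets with more than $L^{d-1/4}$ sites is $cL^{d-1/2}$-visible.
\item[(ii)] Let $K$ be a multiplier with $\theta=\|K\|>0$, and let $y>0$. The family of sets $R$ such that $Q_K(R)\ge y\ge\theta^2L^d+2\theta|R|$ is $(cy-2)$-visible.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi_x=\ind_{\{\xi_x>1\}}-\bbP(\xi_x>1)$. These variables are centered under $\bbP$. Under $\bbP_R$ they are independent with means $\mathsf m\ind_R(x)$, where $\mathsf m=\bbE[(\xi_0-1)_+]>0$. Part (i) follows from Hoeffding's inequality, with $\cE=\{\sum_{x\in\Lambda}\psi_x\ge\mathsf mL^{d-1/4}/2\}$.

For (ii), let $\mathsf K$ be the matrix of $Q_K$ on $\ell^2(\Lambda)$. Its spectrum lies in $[0,1]$, its diagonal entries equal $k_0=\int K\le\theta$, and $\|\mathsf K\|_{\mathrm{HS}}^2\le\theta^2L^d\le y$. Put $M=\mathsf K-k_0\,\mathrm{Id}$ and
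\[
\cE=\{\psi\cdot M\psi\ge\mathsf m^2y/4\}.
\]
Then $\bbP(\cE)\le2e^{-cy}$. Now let $R$ be in the family, $q=Q_K(R)$ and $\bar\psi=\psi-\mathsf m\ind_R$. We have
\[
\psi\cdot M\psi=\mathsf m^2(q-k_0|R|)+2\mathsf m\,\bar\psi\cdot M\ind_R+\bar\psi\cdot M\bar\psi .
\]
The first term is at least $\mathsf m^2q/2$. Moreover $\|M\ind_R\|_2^2\le2q+2\theta^2|R|\le3q$. By the Hoeffding and Hanson--Wright inequalities, each of the other two terms is below $-\mathsf m^2q/8$ with $\bbP_R$-probability at most $2e^{-cq}$. Since $q\ge y$, we get $\bbP_R(\cE^c)\le4e^{-cy}$.
\end{proof}

\subsection{Decay of convolution powers}

The point of the next estimate is that its constant does not depend on $p$.

\begin{lemma}\label{lem:halasz}
Let $p$ be a probability measure on $\bbZ^d\setminus\{0\}$, invariant under signed permutations of the coordinates. Then for all $k\ge2$,
\[
\int_{\bbT^d}|\hat p|^k\le C_d\,k^{-d/2}\,\|p\|_2^2 .
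\]
\end{lemma}

\begin{proof}
The function $\varphi(t)=(1-\hat p(t)^2)^{1/2}$ equals $2^{-1/2}$ times the norm of $x\mapsto1-e^{it\cdot x}$ in $L^2(p*p)$. It is therefore subadditive. Let $E_s=\{\varphi\le s\}$, and let $B\subset\bbT$ be its projection on the first coordinate. By symmetry, $E_s\subset B^d$.

If $t\in E_s$ then $(t_1,-t_2,\dots,-t_d)\in E_s$, so $(2t_1,0,\dots,0)\in E_{2s}$. The set $B'=\{2b:b\in B\}$ has measure $|B'|\ge|B|$. Its $m$-fold sumset $mB'$ satisfies $(mB')^d\subset E_{2dms}$. For non-empty compact subsets of the circle, Kneser's inequality \cite{Kne} states that $|B_1+B_2|\ge\min(1,|B_1|+|B_2|)$. Hence
\[
|E_{2dms}|\ge\min(1,m|B|)^d\ge\min(1,m^d|E_s|).
\]
By Parseval's identity, $|E_{1/2}|\le\frac43\|p\|_2^2\le\frac23$. Taking $m=\lfloor1/(4ds)\rfloor$ when $s\le1/(4d)$, we deduce that $|E_s|\le C_ds^d\|p\|_2^2$ for all $s\le\frac12$. The lemma now follows from
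\[
\int|\hat p|^k\le\int_{E_{1/2}}e^{-k\varphi^2/2}+(3/4)^{(k-2)/2}\|p\|_2^2 .\qedhere
\]
\end{proof}

\end{document}
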